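# Mapping Class Groups are Almost Convex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Σ be an orientable surface of finite type. We show that the mapping class group of Σ, and each of its finite index subgroups, is almost convex with respect to some finite generating set. We first build a weighted graph on which the group acts, and whose balls are star-shaped for subsurface projections. We then convert this graph into a Cayley graph, by a method that applies to any group with a suitable contracting free subgroup.

## Introduction.

Cannon [C] called a group *almost convex* if nearby points on a sphere of its Cayley graph can be joined by short paths inside the ball. He showed that the Cayley graph can then be built by a simple local procedure. The property concerns exact word length, and it depends on the generating set [T]. It holds for hyperbolic and Euclidean groups [C] and always fails for lattices in Sol [CFGT]. Shapiro and Stein [SS] found almost convex generating sets for all the remaining closed geometric 3-manifolds.

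Among the groups of low-dimensional topology, mapping class groups are a natural next case. They are automatic [Mo], and the Masur–Minsky formula [MM2] estimates word length, but only up to a multiplicative error. Braid groups are almost convex by virtue of their Garside structure ([H], [E]). Haettel, Hoda and Petyt [HHP] constructed invariant metrics on mapping class groups with median convex balls, but these are not word metrics. Rafi and Verberne [RV] showed that word geodesics can behave badly: their shadows in the curve graph need not be quasigeodesics. As far as we know, almost convexity was open for every closed surface of genus at least three. We prove

**Theorem 1.** *Let Σ be a closed orientable surface with finitely many punctures (possibly none). Every finite index subgroup of* Mod(Σ) *is almost convex with respect to some finite generating set.*

The generating sets are far from standard, and we make no claim about Dehn twist generators or about growth series.

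Section 1 fixes notation and recalls the geometry of subsurface projections. In Section 2 we construct a weighted graph in which moves in smaller subsurfaces are much cheaper. Its layout follows the hierarchies of [MM2]. The idea of making peripheral or central moves cheap comes from [NS] and [SS]; see also [AC]. In Section 3 we show that this graph is almost convex. It has many orbits of vertices, so it is not a Cayley graph. Section 4 removes this defect by the following general theorem, whose terms are defined in Section 1.

**Theorem 2.** *Let $G$ act freely, with finitely many orbits of vertices, on an almost convex graph $X$. Suppose that $G$ has a malnormal free subgroup of rank two which is constricting in $X$. Then $G$ is almost convex with respect to some finite generating set.*

## 1. Background and definitions.

A group with a finite symmetric generating set is *almost convex* if there is $K$ such that any two elements of length $n$ at distance at most 2 are joined by a path of length at most $K$ in the ball of radius $n$.

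Graphs are connected and locally finite. A graph is *almost convex* if there are a constant $C$ and a function $K$ with this property: any two vertices of a ball $B(w,n)$ at distance at most $r$ are joined by a path of length at most $K(r)$ in $B(w,n+C)$. Note that $C$ does not depend on $r$.

Let $G$ act on a graph $X$ with base vertex $o$. Let $F\le G$ be free of finite rank, viewed as the vertex set of its Cayley tree. We call $F$ *constricting* if there are a coarsely Lipschitz map $\pi:X\to F$ and a constant $B$ such that:

- $\pi(fo)$ is within $B$ of $f$, for all $f\in F$;
- if the tree segment $[\pi x,\pi y]$ has length at least $B$, then every geodesic from $x$ to $y$ passes within $B$ of $zo$, for every vertex $z$ of that segment.

This is a form of strong contraction; compare [Si2], [ACT].

The letter $C$ denotes a constant which may change from line to line. The words *bounded*, *near*, *far* and the sign $\approx$ refer to such constants. Constants in a conclusion may depend on those in the hypotheses.

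Now let Σ have genus $g$ and $p$ punctures. Assume that $\xi(\Sigma)=3g-3+p\ge2$, and put $G=\mathrm{Mod}(\Sigma)$. A *domain* is an isotopy class of connected essential subsurfaces, other than a pair of pants. We identify an annulus with its core $\alpha$, and set $\partial\alpha=\alpha$ and $\xi(\alpha)=0$.

Write $V\preceq W$ if $V$ can be isotoped into $W$. This includes the boundary annuli of $W$. The other domains $V\preceq W$ are *interior* to $W$. A domain *cuts* a multicurve Γ if some curve of Γ cannot be isotoped off it. Let $H_W\le G$ consist of the classes supported in $W$, and let $T_\alpha$ be the Dehn twist about $\alpha$.

Suppose $G$ acts freely, with finitely many orbits of vertices, on a graph with metric $d$. Assign markings to the vertices equivariantly. This gives coarsely Lipschitz projections $\pi_U$ to the curve graphs of the domains, which are uniformly hyperbolic [MM1]. Write $d_U(x,y)$ for the distance between projections, and $[x,y]_U$ for a geodesic joining them. We use the following standard facts.

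**(F1)** [MM2] For large θ, $d(x,y)$ is comparable, up to additive and multiplicative constants, to the sum of those $d_U(x,y)$ that exceed θ. If all $d_U(x,y)\le r$, then $d(x,y)\le (r+2)^C$. Indeed, a hierarchy from $x$ to $y$ has bounded depth, and its geodesics have length at most $r+C$.

**(F2)** If $V\ne U$ is interior to $U$ and $\partial V$ is far from $[x,y]_U$, then $d_V(x,y)$ is bounded [MM2]. If $U,V$ are neither nested nor disjoint, then one of $d_U(x,\partial V)$, $d_V(x,\partial U)$ is bounded [B]. Hence there is $L_0$ such that, if $d_V(x,y)\ge L_0$, then $\pi_U(\partial V)$ is near $[x,y]_U$ for every $U$ cutting $\partial V$.

**(F3)** [BKMM] The *product region* $P(\Gamma)$ consists of the $x$ for which $d_U(x,\Gamma)$ is below a fixed large constant whenever $U$ cuts Γ. Write $P(W)=P(\partial W)$. The stabilizer of Γ acts coboundedly on $P(\Gamma)$, and there are finitely many $G$-orbits of pairs $(x,\Gamma)$ with $x$ near $P(\Gamma)$. There is a coarsely Lipschitz *gate map* $\mathfrak g$ to $P(\Gamma)$, with $\pi_U(\mathfrak gx)\approx\pi_U(\Gamma)$ if $U$ cuts Γ and $\pi_U(\mathfrak gx)\approx\pi_U(x)$ otherwise. Both $d(x,\mathfrak gx)$ and $d(x,P(\Gamma))$ are comparable to the sum of the large terms $d_U(x,\Gamma)$.

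**(F4)** Let $\mathcal U$ be a family of disjoint domains. The groups $H_U$, $U\in\mathcal U$, commute; call their product $H_{\mathcal U}$. Let $x$ be near $P(\partial\mathcal U)$. Then $y$ is near $H_{\mathcal U}x$ if and only if $d_V(x,y)$ is bounded for all $V$ which cannot be isotoped into a member of $\mathcal U$. This follows from (F1) and (F3), since the product over all components and annuli of a multicurve has finite index in its stabilizer.

**(F5)** Suppose $d_U(x_{i-1},x_i)$ is bounded for $1\le i\le n$ and all $U$ in some family. Then the sum of the large terms $d_U(x_0,x_n)$ over that family is at most $Cn$.

To see this, call $i$ central for $U$ if $x_0,x_i,x_n$ have pairwise far projections to $U$. A large term has at least $d_U(x_0,x_n)/C$ central indices. By (F2), the domains for which a given index is central are pairwise nested or disjoint, so their number is bounded.

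**(F6)** For each curve α there is an integer valued function $t_\alpha$ with $t_\alpha(T_\alpha x)=t_\alpha(x)+1$ and $|t_\alpha(x)-t_\alpha(y)|\approx d_\alpha(x,y)$. A multitwist about curves disjoint from α and distinct from it changes $t_\alpha$ by a bounded amount [MM2].

**(F7)** [BM] Say that $z$ is *between* $x$ and $y$ if $\pi_U(z)$ is near $[x,y]_U$ for all $U$. There is a coarsely Lipschitz *median* $\mu(x,y,z)$ which is between each two of its arguments.

## 2. A weighted graph.

We define a graph $X(W)$ for each homeomorphism type of compact oriented surface $W$, punctures allowed, which is an annulus or has $\xi(W)\ge1$. Parametrize the boundary circles. Let $\mathrm{Mod}(W)$ be the mapping class group fixing the boundary pointwise. It has finite index in the group $\widehat{\mathrm{Mod}}(W)$ of classes which respect the parametrization but may permute the circles.

If $W$ is an annulus, $X(W)$ is the line, the Cayley graph of $\mathrm{Mod}(W)=\mathbb Z$. Otherwise start with a Cayley graph of $\widehat{\mathrm{Mod}}(W)$. Choose representatives $V_i$ for the finitely many orbits of proper domains in $W$, including the boundary annuli. For each $i$, adjoin the graph
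$$\widehat{\mathrm{Mod}}(W)\times_{\mathrm{Mod}(V_i)}X(V_i),$$
and join each $g\in\widehat{\mathrm{Mod}}(W)$ to $[g,1]$ by an edge. Then $\widehat{\mathrm{Mod}}(W)$ acts freely on $X(W)$, with finitely many orbits of vertices.

Put $X_0=X(\Sigma)$, with metric $d$. The construction attaches, at various depths, copies of $X(W)$ along domains $W$ of Σ. Each copy is divided by the kernel of $\mathrm{Mod}(W)\to G$. We call these copies *$W$-sheets*, and $X_0$ itself is the Σ-sheet. The *top* vertices of a sheet are those in no smaller sheet. The *level* of an edge is the domain of the smallest sheet containing it. An edge *cuts* Γ if its level does.

The group $H_W$ acts cocompactly on each $W$-sheet. As there are finitely many $G$-orbits of sheets, each $W$-sheet lies near $P(W)$. By (F4), $\pi_V$ has bounded diameter on a $W$-sheet unless $V\preceq W$.

Two embeddings of a non-annular surface with the same image differ, up to isotopy, by an element of $\widehat{\mathrm{Mod}}$. Hence any two $W$-sheets are related by an $H_W$-equivariant isomorphism, which changes projections to interior domains of $W$ by a bounded amount. This is our reason for using the larger group.

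We make two further modifications. First, choose $A$ so that
$$|t_\alpha(u)-t_\alpha(v)|\le A \tag{1}$$
in the following situation: $(v,v')$ is an edge of $X_0$; τ is a multitwist about curves disjoint from α and distinct from it; and $u$ equals $\tau v'$ or lies with it in a $W$-sheet with $\alpha\not\preceq W$. For each edge $(v,v')$ of $X_0$ with non-annular level $W$, and each multitwist τ about $\partial W$ with exponents in $[-A,A]$, add an edge $(v,\tau v')$ of level $W$. The added edges are counted as part of the sheet.

Second, give each edge of level $W$ the length $w(W)=\Lambda^{\xi(W)}$, where Λ is a large odd integer to be chosen. Call the result $X$. Write $D$ for its metric and $|p|$ for the length of a path. Until Λ is chosen, constants are independent of Λ, and nearness refers to $d$.

For a vertex $x$ and $h\in H_W$, choose a $W$-sheet and a top vertex $v$ of it whose projections to interior domains of $W$ are near those of $x$. Let $\ell_W(x,h)$ be the weighted distance from $v$ to $hv$ within the sheet.

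**Lemma 3.** *The following hold up to an additive error $Cw(W)$.*

1. *$\ell_W(x,h)$ is independent of the choices. It is unchanged if the projections of $x$ to interior domains of $W$ change by a bounded amount.*
2. *$\ell_W(x,h'h)\le\ell_W(x,h)+\ell_W(hx,h')$.*
3. *If $V\preceq W$, $x$ is near $P(V)$ and $h\in H_V$, then $\ell_W(x,h)\le\ell_V(x,h)$.*
4. *If $x$ is near $P(W)$ and $hx$ is near $x$, then $\ell_W(x,h)=0$.*

*Proof.* All edges in a $W$-sheet have length at most $w(W)$. For (1) we may use a single sheet. By (F4), two choices of $v$ differ by a boundary multitwist, which commutes with $h$, and a bounded number of edges. Part (2) is the triangle inequality. For (3), the $W$-sheet contains a $V$-sheet within a bounded number of edges of $v$. Part (4) involves only finitely many configurations up to the action of $G$. ∎

Let $|p|_\Gamma$ be the total length of the edges of $p$ which cut Γ.

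**Theorem 4.** *If Λ is large enough, there is $C=C(\Lambda)$ such that, for every multicurve Γ with gate map $\mathfrak g$ and every path $p$ from $x$ to $y$,*
$$D(\mathfrak gx,\mathfrak gy)\le|p|-\tfrac12|p|_\Gamma+C.$$

*Proof.* For a domain $W$, let $\mathcal U(W)$ consist of the maximal domains among those $U\preceq W$ which do not cut Γ. These are disjoint, since two that meet would fill a larger one. If $W$ cuts Γ, they have smaller complexity than $W$.

If $x$ is near $P(W)$, then $\mathfrak gx$ is near $P(\partial\mathcal U(W))$. Indeed, let $V$ cut $\partial\mathcal U(W)$. If $V$ cuts Γ, then $\pi_V(\mathfrak gx)\approx\pi_V(\Gamma)$. If not, then $V$ is neither contained in $W$ nor disjoint from it, so $\pi_V(\mathfrak gx)\approx\pi_V(x)\approx\pi_V(\partial W)$. Both Γ and $\partial W$ are disjoint from $\partial\mathcal U(W)$, so the assertion follows.

We prove the following by induction on $\xi(W)$.

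*Claim. Let $p$ be a path in a $W$-sheet between top vertices $x,y$. There are $k_U\in H_U$, for $U\in\mathcal U(W)$, whose product carries $\mathfrak gx$ near $\mathfrak gy$, and*
$$\sum_U\ell_U(x,k_U)\le|p|-\tfrac12|p|_\Gamma+Cw(W).$$

If $W$ does not cut Γ, then $\mathcal U(W)=\{W\}$ and $|p|_\Gamma=0$. Take $k_W$ carrying $x$ to within a bounded number of edges of $y$ in the sheet. If $W$ is an annulus cutting Γ, then $\mathcal U(W)$ is empty and $\mathfrak gx\approx\mathfrak gy$.

Otherwise put $\mathcal U=\mathcal U(W)$, and let $x=x_0,\dots,x_n=y$ be the successive top vertices on $p$. The points $\mathfrak gx_i$ have nearby projections to every domain not contained in a member of $\mathcal U$. By (F4) there are points $y_i\approx\mathfrak gx_i$ in the $H_{\mathcal U}$-orbit of $y_0=\mathfrak gx$.

Call an element *short* at a vertex if it moves that vertex a bounded distance. By the finiteness in (F3), an element of $H_{\mathcal U}$ which is short at a point near $P(\partial\mathcal U)$ is a product of short elements of the groups $H_U$. The segment of $p$ from $x_i$ to $x_{i+1}$ is of one of two kinds.

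- It is one edge of level $W$. Then $y_{i+1}$ is obtained from $y_i$ by a short element of $H_{\mathcal U}$.
- It consists of two edges of level $W$ and a path $p'$ between top vertices of a smaller $W'$-sheet. Apply the Claim to $p'$. Each resulting factor $k_{U'}$ lies in some $H_U$ with $U'\preceq U\in\mathcal U$. Their product carries $y_i$ near $y_{i+1}$, and a short element of $H_{\mathcal U}$ corrects the error.

We have thus moved $y_0$ to $y_n$ by a sequence of factors, boundedly many per segment, each assigned to some $U\in\mathcal U$. Let $k_U$ be the ordered product of those assigned to $U$. Factors assigned to different domains commute, so $\prod k_U$ carries $y_0$ to $y_n$.

By (F4), omitting the factors assigned to other domains changes projections to interior domains of $U$ only boundedly. So Lemma 3 lets us estimate each factor at the point where it was applied. A short factor costs at most $Cw(U)$. A factor $k_{U'}$ is applied near $P(U')$, and costs at most its $\ell_{U'}$-value plus $Cw(U)$. Since $w(U)$ and $w(W')$ are at most $w(W)/\Lambda$,
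$$\sum_U\ell_U(x,k_U)\le\sum_{p'}\bigl(|p'|-\tfrac12|p'|_\Gamma\bigr)+nCw(W)/\Lambda .$$
Every segment contains an edge of level $W$, and this edge cuts Γ. So the Claim holds once $\Lambda\ge2C$. The induction has finitely many stages, and its constants do not depend on Λ, so one Λ works throughout.

Finally, extend an arbitrary path to top vertices of $X$, take $W=\Sigma$, and apply Lemma 3. ∎

We now fix Λ. From here on constants may depend on it.

Every nontrivial path lies in a sheet whose domain is the level of one of its edges. So a path with no edge cutting Γ lies in a $W$-sheet where $W$ does not cut Γ. Along such a path, the distance to $P(\Gamma)$ varies boundedly, and so does $\pi_U$ for each $U$ cutting Γ.

**Corollary 5.** *A geodesic with both ends within $R$ of $P(\Gamma)$ has at most $C(R+1)$ edges cutting Γ, and stays within $C(R+1)$ of $P(\Gamma)$.*

*Proof.* We have $|p|\le D(\mathfrak gx,\mathfrak gy)+C(R+1)$, so Theorem 4 bounds $|p|_\Gamma$. The preceding remark gives the second assertion. ∎

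## 3. Geodesics in the weighted graph.

An edge *moves* $V$ if $V\preceq W$, where $W$ is its level. On a path with no edge moving $V$, the projection $\pi_V$ has bounded diameter. A *$V$-edge* is one which moves $V$ but does not cut $\partial V$. Its level is $V$ or has $V$ as a boundary annulus, so it lies near $P(V)$.

The *$V$-stretch* of a geodesic is the smallest subpath containing all its $V$-edges. By Corollary 5, it stays near $P(V)$ and has at most $N$ edges cutting $\partial V$, for a uniform $N$.

Moving inside a subsurface can accumulate twisting about its boundary. The edges added in Section 2 let us cancel this at no cost. Let $e_1,\dots,e_n$ be the α-edges of a geodesic $p$. Let $\delta_i$ be the change in $t_\alpha$ from the start of $e_i$ to the start of $e_{i+1}$, or to the end of $e_n$ if $i=n$. Call $i$ *regular* if no edge in this interval cuts α. At most $N$ indices are irregular, and every $\delta_i$ is bounded.

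**Lemma 6.** *If $i$ is regular, $e_i=(v,v')$, and $\delta'$ is an integer between $0$ and $\delta_i$, then $(v,T_\alpha^{\delta'-\delta_i}v')$ is an edge of the same level or a single vertex.*

*Proof.* Suppose $e_i$ has level α. The following edge, if any, moves α, so regularity gives $\delta_i=\pm1$, and the assertion is clear.

Otherwise $e_i$ comes from an edge of $X_0$ and a multitwist in which $T_\alpha$ has exponent $a\in[-A,A]$. By (1), $\delta_i=a+b$ with $|b|\le A$. The new exponent $\delta'-b$ lies between $-b$ and $a$, so it is allowed. ∎

**Corollary 7.** *Suppose $x,y$ are near $P(\alpha)$, and $t_\alpha(T_\alpha^jy)$ lies between $t_\alpha(x)$ and $t_\alpha(y)$. Then $D(x,T_\alpha^jy)\le D(x,y)+C$.*

*Proof.* A geodesic from $x$ to $y$ has boundedly many edges cutting α. So the sum $s$ of its regular $\delta_i$ is near $t_\alpha(y)-t_\alpha(x)$. Use Lemma 6 to change this sum to any desired integer between $0$ and $s$. After each replacement, translate the rest of the path by the corresponding power of $T_\alpha$. The path gets no longer, and we can make it end near $T_\alpha^jy$. ∎

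Call a geodesic *tidy* if, for every α, the function $t_\alpha$ is uniformly close to a monotone function on the α-stretch.

**Lemma 8.** *Any two vertices are joined by a tidy geodesic.*

*Proof.* Start with any geodesic $p$, and index its vertices as $p(s)$. Let $I_\alpha$ be the smallest closed time interval containing all its α-edges except the first $N+1$ and the last $N+1$. It may be empty.

If α and β intersect, then $I_\alpha\cap I_\beta=\emptyset$. For otherwise, say the α-stretch starts no later than the β-stretch. It then contains $N+1$ β-edges, all of which cut α, a contradiction.

Let $u_0=0,\dots,u_m$ be the partial sums of the regular $\delta_i$ with $e_i$ in $I_\alpha$. If $u_m\ge0$, put $u_k'=\min(u_m,\max_{l\le k}u_l)$. If $u_m<0$, proceed symmetrically. Then $u'$ is monotone and has the same endpoints as $u$. Each increment of $u'$ lies between $0$ and the corresponding increment of $u$. Let $j_\alpha(s)$ be the current value of $u'-u$. It changes only across regular α-edges, and it vanishes outside $I_\alpha$ and at its ends. Put
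$$p'(s)=\prod_\alpha T_\alpha^{j_\alpha(s)}\,p(s).$$
The twists in use at any one step commute. By Lemma 6, $p'$ is a path with the same ends as $p$ and no greater length. So it is a geodesic, and no edge has collapsed. Since $p(s)$ is near $P(\alpha)$ for $s\in I_\alpha$, (F4) and (F6) give, for every α,
$$t_\alpha(p'(s))\approx t_\alpha(p(s))+j_\alpha(s).$$
Thus $t_\alpha\circ p'$ is close to a monotone function on $I_\alpha$.

Let $J$ be the time interval of the α-stretch of $p'$. If $J\subset I_\beta$ for some β intersecting α, then $p'$ is near $P(\beta)$ on $J$, and $t_\alpha$ varies boundedly there.

Otherwise, $j_\beta$ vanishes somewhere on $J$ for each β intersecting α. It changes only across edges which remain β-edges in $p'$. These cut α, so $J$ contains at most $N$ of them, and $j_\beta$ is bounded on $J$. Twists disjoint from α preserve $P(\alpha)$. Hence $p$, like $p'$, is near $P(\alpha)$ on $J$. By Corollary 5, only boundedly many edges of $p$ in $J\setminus I_\alpha$ move α. So $t_\alpha\circ p'$ varies boundedly on each component of $J\setminus I_\alpha$, and $p'$ is tidy. ∎

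**Theorem 9.** *On a tidy geodesic $p$, the vertex $p(t)$ is between $p(s)$ and $p(u)$ whenever $s\le t\le u$, with a uniform constant.*

*Proof.* Let $r_V$ be the largest distance from $\pi_V(p(t))$ to $[p(s),p(u)]_V$, over all $s\le t\le u$. Let $r=\sup_Vr_V$, which is finite, and put $\lambda=2+\log(r+2)$. We show that $r\le\lambda^C$, which bounds $r$.

*Step 1. On a subpath with no $V$-edges, $\pi_V$ has diameter at most $C\lambda$.* (Compare the logarithmic estimates in [RV].)

Choose successive vertices $x_0,\dots,x_m$ on the subpath with $d_V(x_{i-1},x_i)\ge L_0$, where $m+1$ is comparable to the diameter. Let $\omega_i$ count the edges cutting $\partial V$ from $x_{i-1}$ to $x_i$. We may take $L_0$ so large that some edge there moves $V$. Then $\omega_i\ge1$.

For $U$ cutting $\partial V$, (F2) puts $\pi_U(\partial V)$ near $[x_{i-1},x_i]_U$. So the $U$-distance from either endpoint to $\partial V$ is at most $d_U(x_{i-1},x_i)+C$. The path from $x_{i-1}$ to $x_i$ consists of at most $2\omega_i+1$ pieces, on each of which all these $\pi_U$ vary boundedly. By (F3) and (F5), both endpoints are within $C\omega_i$ of $P(V)$. Corollary 5 now gives
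$$\omega_{i+1}+\dots+\omega_{j-1}\le C(\omega_i+\omega_j).$$
Widening a window of indices by one on each side therefore multiplies its sum by at least $1+1/C$. So $\omega_2+\dots+\omega_{m-1}$ is at least exponential in $m$.

On the other hand, $\pi_U(\partial V)$ is near both $[x_0,x_1]_U$ and $[x_1,x_2]_U$. Hence $d_U(x_1,\partial V)\le r+C$. By (F1), $x_1$ is within $(r+2)^C$ of $P(V)$, and so is $x_{m-1}$. Corollary 5 bounds $\omega_2+\dots+\omega_{m-1}$ by $(r+2)^C$. Thus $m\le C\lambda$.

*Step 2. $r_V\le\lambda^C$, by induction on $\xi(V)$.*

By Step 1 it suffices to work on the $V$-stretch. For annuli we are then done, as $p$ is tidy. Let $V$ be non-annular, and let $\kappa=\lambda^C$ bound $r_U$ for the smaller domains $U\preceq V$. Fix times $a<b$ in the stretch. Put $\sigma=[p(a),p(b)]_V$, and let ρ be the greatest distance from σ attained by $\pi_V\circ p$ on $[a,b]$.

For $u<v$ in $[a,b]$, let $n(u,v)$ count the edges moving $V$ between these times. We claim that, if $[p(u),p(v)]_V$ stays far from σ, then
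$$n(u,v)\le\bigl(\kappa+d_V(p(u),p(v))\bigr)^C. \tag{2}$$
Let $U\ne V$ be interior to $V$. Then $\partial U$ is far from one of the two geodesics. So $d_U(p(u),p(v))$ or $d_U(p(a),p(b))$ is bounded. In either case $d_U(p(u),p(v))\le2\kappa+C$. Extend $\partial V$ by a pants decomposition of $V$ to a multicurve Γ with $p(u)$ near $P(\Gamma)$. By (F1), the distance from $p(v)$ to $P(\Gamma)$ is bounded by an expression of the form in (2). Every edge moving $V$ cuts Γ, so Corollary 5 proves (2).

Between times $u$ and $v$, the projection $\pi_V\circ p$ is a coarse path with $n(u,v)+1$ bounded steps. We use two facts about hyperbolic spaces.

- A geodesic joining the ends of a coarse path with $n$ steps lies within $C\log(n+2)$ of that path.
- If two points are within $h$ of σ, and the geodesic between them stays at distance at least $h'\ge C$ from σ, then they are at most $2(h-h')+C$ apart.

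Choose $n_0=(\kappa+\rho)^C$ larger than the bound in (2) for points at distance $2\rho+C$. If ρ is at most a fixed large multiple of $\log n_0$, we are done, so assume it is not. Start at a time $t$ where ρ is attained. Extend in each direction, to times $u$ and $v$, for as long as the distance to σ is at least $\rho/2$ and at most $n_0$ edges moving $V$ have been crossed.

By the first fact, geodesics joining points of this subpath stay at least $\rho/2-C\log n_0\ge\rho/4$ from σ. By the second, they have length at most $2\rho+C$. So (2) gives $n(u,t),n(t,v)<n_0$. Both extensions therefore stopped at distance about $\rho/2$ from σ. The second fact now gives $d_V(p(u),p(v))\le C\log n_0$, and (2) gives
$$\rho\le C\bigl(n(u,v)+1\bigr)\le\bigl(\kappa+\log(\kappa+\rho)\bigr)^C.$$
Hence $\rho\le\kappa^C$, which completes the induction. ∎

We can now show that balls are star-shaped.

**Theorem 10.** *If $z$ is between $x$ and $y$, then $D(x,z)\le D(x,y)+C$.*

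*Proof.* We prove this for $x,y$ near $P(\Gamma)$, by downward induction on the number of curves in Γ. The case $\Gamma=\emptyset$ is the theorem. Note that $z$ is also near $P(\Gamma)$.

Let $p$ be a tidy geodesic from $x$ to $y$. Call a domain *inner* if it does not cut Γ and is not an annulus of Γ. Fix a large θ. Let $b$ be the first vertex of $p$ such that, for some inner $V$, the point $\pi_V(b)$ is at least θ from $[x,z]_V$. If there is no such vertex, let $b=y$. Once θ is fixed, constants may depend on it.

For every $U$ other than an annulus of Γ, the point $\pi_U(b)$ is near $[x,z]_U$. Hence $\pi_U(z)$ is near $[b,y]_U$. Apply to $z$ a multitwist about Γ, to obtain $z'$ with $t_\alpha(z')$ near the median of $t_\alpha(b),t_\alpha(z),t_\alpha(y)$ for each $\alpha\in\Gamma$. Then $z'$ is between $b$ and $y$. Also $t_\alpha(z)$ is between $t_\alpha(x)$ and $t_\alpha(z')$, up to bounded error. By Corollary 7,
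$$D(x,z)\le D(x,z')+C.$$
Since $b$ lies on a geodesic from $x$ to $y$, it suffices to prove
$$D(b,z')\le D(b,y)+C. \tag{3}$$
This is clear if $b=y$. That covers the case where Γ is a pants decomposition, since there are then no inner domains.

Otherwise let $V$ be the inner domain found above. By Theorem 9, the projections of $x,z,b,y$ lie near $[x,y]_V$ in this order, and $d_V(z,b)$ is about θ. We take θ so large that $d_V(x,b)$, $d_V(z,b)$ and $d_V(z,y)$ exceed $L_0$, and that $[x,z]_V$ is far from $[b,y]_V$.

Let $U$ cut $\partial V$. By (F2), $\pi_U(\partial V)$ is near $[x,b]_U$, $[z,b]_U$ and $[z,y]_U$. Since $\pi_U(b)$ is near $[x,z]_U$, the first two conditions give $\pi_U(b)\approx\pi_U(\partial V)$. This point is then near both $[x,z]_U$ and $[z,y]_U$, so it is near $\pi_U(z)$. Thus $b$ and $z$ are near $P(V)$.

Next let $U\ne V$ be interior to $V$. Then $\partial U$ is far from $[x,z]_V$ or from $[b,y]_V$. So $\pi_U(x)\approx\pi_U(z)$ or $\pi_U(b)\approx\pi_U(y)$. Either alternative gives $\pi_U(b)\approx\pi_U(z)$.

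It follows that there is a curve $\beta\notin\Gamma$ such that $b$, $z$ and $z'$ are near $P(\Gamma\cup\beta)$. If $V$ is an annulus, take its core. Otherwise take a curve of the marking which $b$ induces on $V$.

Let $y'$ be the gate of $y$ in $P(\Gamma\cup\beta)$. Theorem 4 gives $D(b,y')\le D(b,y)+C$. By (F3), $z'$ is between $b$ and $y'$. The inductive hypothesis gives $D(b,z')\le D(b,y')+C$, and (3) follows. ∎

Subdivide the edges of $X$ into edges of length one. As Λ is odd, $G$ still acts freely on the vertices.

**Corollary 11.** *The graph $X$ is almost convex.*

*Proof.* Let $q,q'\in B(w,n)$ be at distance at most $r$. As $v$ runs along a geodesic from $q$ to $q'$, the medians $\mu(w,q,v)$ form a coarse path from $q$ to $\mu(w,q,q')$, of length at most $C(r+1)$. Each of them is between $w$ and $q$, with a constant independent of $r$. By Theorem 10 they lie in $B(w,n+C)$. Do the same from $q'$. ∎

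A finitely generated subgroup of $G$ is *convex cocompact* if its orbit map to the curve graph of Σ is a quasi-isometric embedding; see [KL].

**Lemma 12.** *A free convex cocompact subgroup $F\le G$ is constricting in $X$.*

*Proof.* Let $\pi(x)$ be an $f\in F$ minimizing $d_\Sigma(x,fo)$. This map is coarsely Lipschitz, and $\pi(fo)\approx f$. A tree geodesic has quasigeodesic shadow in the curve graph, so (F2) bounds the diameter of $\pi_U(Fo)$ for all proper $U$.

Let $z$ lie on $[\pi x,\pi y]$, far from both ends. By Theorem 9, a tidy geodesic from $x$ to $y$ has a vertex $b$ with $d_\Sigma(b,zo)$ bounded. Let $U$ be a proper domain. If $\partial U$ is far from $\pi_\Sigma(zo)$, then $d_U(b,zo)$ is bounded by (F2). Otherwise $\partial U$ is far from $[x,\pi(x)o]_\Sigma$ and $[y,\pi(y)o]_\Sigma$. Then $\pi_U(x)\approx\pi_U(zo)\approx\pi_U(y)$, and Theorem 9 again bounds $d_U(b,zo)$. By (F1), $b$ is near $zo$. Therefore
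$$D(x,y)\ge D(x,zo)+D(zo,y)-C. \tag{4}$$
After enlarging $C$, this holds for every $z\in[\pi x,\pi y]$, provided that this segment is long.

Now take any geodesic from $x$ to $y$, and $z$ far from both ends of $[\pi x,\pi y]$. Since $F$ is a tree, the geodesic has a vertex $b$ with $\pi b\approx z$. Apply (4) to the pairs $(x,b)$ and $(b,y)$, at the point $\pi b$. Adding gives $D(b,\pi(b)o)\le C$. Each remaining vertex of the segment is near such a $z$. ∎

## 4. From graphs to generating sets.

We turn to the general setting of Theorem 2. Write $D$ for the metric of $X$, and $F=\langle a,b\rangle$ for the given subgroup. We will identify each vertex with a group element that lies far away along a coset of $F$. Small cancellation keeps the resulting shortcuts under control.

Each coset $Q=gF$ is a tree. It has a projection $\pi_Q$ obtained by translating π, and we write $d_Q$ for the distance between projections. We need three standard consequences of the hypotheses (compare [Si2]).

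1. *A geodesic with both ends near $Qo$ stays near $Qo$.* Either it is short, or it passes near every vertex of a tree segment joining its ends.
2. *If $Q'\ne Q$, then $\pi_Q(Q'o)$ is bounded.* Otherwise, by (1), some geodesic would stay near both orbits for a long time. By local finiteness, a nontrivial element would then stabilize both cosets, contradicting malnormality.
3. *If $Q'\ne Q$, then one of $d_Q(x,Q'o)$ and $d_{Q'}(x,Qo)$ is bounded.* If the first is large, a geodesic from $x$ to $y=\pi_{Q'}(x)o$ has a vertex $w$ near $Qo$. If the second is also large, this geodesic passes near $y$ before reaching $w$. Then $w$ is near $y$, which bounds the second quantity.

Let $o=o_1,\dots,o_m$ represent the orbits of vertices. For a large integer $k$, put $L=k^2$, $a_1=1$, and
$$a_i=ab^{ik+1}\,ab^{ik+2}\cdots ab^{ik+k}\qquad(2\le i\le m).$$
These positive words have length at least $L$, and all the exponents are distinct. So for $k$ large, the tree segments $[g,ga_i]$ belonging to distinct pairs $(g,i)$ overlap in length at most $L/20$. Below, $C$ is independent of $L$, and $C_L$ may depend on it.

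Define $\varphi(go_i)=ga_i$, and let
$$\mathcal G=\{\varphi(u)^{-1}\varphi(v): u,v\text{ adjacent in }X\}.$$
This is a finite symmetric generating set. Form $\widehat X$ from $X$ by adding an edge of length zero from $go_i$ to $ga_io$, for each $g$ and each $i\ge2$. Call this edge a *spoke* of the coset $gF$. Collapsing the spokes gives the Cayley graph, so $\widehat X$-distance is the word distance between images under φ.

A simple path has at most two consecutive spokes. So $D$ and the $\widehat X$-distance are comparable, with constants depending on $L$. A *$\widehat X$-geodesic* will mean a simple shortest path. Its subpaths without spokes are geodesics of $X$.

**Lemma 13.** *Let $L$ be large, and let γ be an $\widehat X$-geodesic from $x$ to $y$.*

(a) *If γ uses a spoke of $Q$, then $d_Q(x,y)\ge L/C-C$, and the spoke lies within $C_L$ of $[\pi_Qx,\pi_Qy]\,o$.*

(b) *If $Q$ is any coset with $d_Q(x,y)\ge C$, then γ passes within $C_L$ of $zo$ for every $z\in[\pi_Qx,\pi_Qy]$.*

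*Proof.* Group the spokes of γ into maximal runs belonging to one coset, and call these cosets $Q_1,\dots,Q_n$. Let $u_j$ be the projection of $Q_{j-1}o$ to $Q_j$, or of $x$ if $j=1$. Let $v_j$ be the projection of $Q_{j+1}o$, or of $y$ if $j=n$.

By constriction, the $X$-geodesic preceding the $j$th run has a vertex near $u_jo$. The one following it has a vertex near $v_jo$. Let $\gamma_j$ be the subpath between these two vertices. It is a shortest path, so its length is at most $C(d_{Q_j}(u_j,v_j)+1)$.

In the tree $Q_j$, the path $\gamma_j$ determines a route from $u_j$ to $v_j$, made of spoke segments and connecting segments. Each connecting segment comes from an $X$-geodesic in $\gamma_j$. Suppose $d_{Q_j}(u_j,v_j)<L/C-C$, for a suitable $C$. Then all connecting segments have length at most $L/10$. Consecutive spokes are distinct, so at most $L/10+L/20$ of each spoke segment cancels at either end. Hence $u_j$ and $v_j$ are at least $L/2$ apart, a contradiction. So $d_{Q_j}(u_j,v_j)\ge L/C-C$.

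For large $L$, induction on $j$ using (3) gives $\pi_{Q_j}(x)\approx u_j$. Symmetrically, $\pi_{Q_j}(y)\approx v_j$. By (1), $\gamma_j$ stays near $Q_jo$. It therefore projects to a quasigeodesic of the tree from $u_j$ to $v_j$, with constants depending on $L$. This proves (a), and it proves (b) when $Q$ is one of the $Q_j$.

Now let $Q$ be any other coset. For each $j$, one of $d_{Q_j}(x,Qo)$ and $d_{Q_j}(y,Qo)$ is large. By (3), $\pi_Q(Q_jo)$ is near $\pi_Q(x)$ or near $\pi_Q(y)$. So one of the $X$-geodesics before, between or after the runs has its ends projecting near $\pi_Q(x)$ and $\pi_Q(y)$. Apply constriction to it. ∎

*Proof of Theorem 2.* Fix $L$ large. Let $g,g'$ have word length $n$ and word distance at most 2. Take $\widehat X$-geodesics $\gamma,\gamma'$ from $o$ to $go$ and $g'o$. Note that $D(go,g'o)\le C_L$.

We first check that each spoke of either path lies within $C_L$ of the other path. Take a spoke of γ, with coset $Q$. By Lemma 13(a), it is $C_L$-close to a point of $[\pi_Qo,\pi_Q(go)]\,o$. The projections of $go$ and $g'o$ are $C_L$-close. If $d_Q(o,g'o)\ge C$, Lemma 13(b) applies to $\gamma'$ and gives what we want. Otherwise $d_Q(go,g'o)\ge L/C-C\ge B$. Then an $X$-geodesic from $go$ to $g'o$ passes near $\pi_Q(go)o$, and $d_Q(o,go)\le C_L$. So the spoke is within $C_L$ of $g'o$.

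Let $f(v)$ be the word length of $\varphi(v)$, and let $T$ be a constant to be chosen. If $n\le T$, join $g$ to $g'$ through the identity. Otherwise choose vertices $q\in\gamma$ and $q'\in\gamma'$ with $f=n-T$. Let $t$ be the largest value of $f$ at a spoke preceding $q$ on γ or preceding $q'$ on $\gamma'$. Put $t=0$ if there is none.

There are vertices $w\in\gamma$ and $w'\in\gamma'$ with $f=t$, from which the paths run to $q$ and $q'$ without spokes. One of them, say $w$, is $o$ or an end of a spoke. So $w$ is within $C_L$ of a vertex of $\gamma'$. At that vertex $f$ is within $C_L$ of $t$, and hence $D(w,w')\le C_L$. Thus
$$D(w,q),\ D(w,q')\le n-T-t+C_L .$$

The distance $D(q,q')$ is bounded in terms of $L$ and $T$. Since $X$ is almost convex, $q$ and $q'$ are joined by a path of bounded length, all of whose vertices satisfy
$$f(v)\le t+D(w,v)\le n-T+C_L+C.$$
These constants do not depend on $T$, so we may choose $T>C_L+C$. Follow γ backwards to $q$, then this path, then $\gamma'$. The image under φ joins $g$ to $g'$ inside the ball of radius $n$, and it has bounded length. ∎

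*Proof of Theorem 1.* If $\xi(\Sigma)\le1$, the mapping class group is finite or virtually free, and [C] applies. Otherwise let $G'$ have finite index in Mod(Σ). It acts freely, with finitely many orbits of vertices, on the almost convex graph $X$ of Corollary 11.

The pseudo-Anosov elements of $G'$ give it nondegenerate hyperbolically embedded subgroups. By [DGO, Theorem 6.14], $G'$ has a maximal finite normal subgroup $Z$, and a hyperbolically embedded subgroup $F\times Z$ with $F$ free of rank two. This subgroup is almost malnormal [DGO, Proposition 4.33]. So the image of $F$ in $G'/Z$ is malnormal.

Hyperbolically embedded subgroups are Morse [Si1], so $F$ is stable. Stable subgroups of mapping class groups are convex cocompact [DT]. By Lemma 12, $F$ is constricting in $X$.

The group $Z$ moves each vertex a bounded distance, and geodesics of $X/Z$ lift to geodesics of $X$. Hence $X/Z$ is almost convex, and $F$ is constricting in it. Theorem 2 gives an almost convex generating set for $G'/Z$.

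Take the full preimage of this set in $G'$, together with $Z$. Elements outside $Z$ have the same length as their images, and every nontrivial path lifts with prescribed endpoints. So $G'$ is almost convex with respect to this generating set. ∎
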